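\documentclass[12pt]{amsart}

\usepackage{amssymb,latexsym}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title[Isolated zeros of the Riemann zeta function]{More than two thirds of the zeros of the Riemann zeta function are isolated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-trivial zero of the Riemann zeta function is $c$-isolated if its ordinate differs from that of every other zero, counted with multiplicity, by more than $c$ times the mean spacing. Lamzouri recently proved that at least $65.52\%$ of the zeros are $c$-isolated for some $c>0$, and that more than half are $1/6$-isolated. We improve both statements unconditionally: at least $67.7\%$ of the zeros are $1/200$-isolated, and at least half are $3/10$-isolated. We also pass half the mean spacing, by showing that at least $30\%$ of the zeros are $1/2$-isolated and at least $5\%$ are $3/5$-isolated.

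The proportion $67.7\%$ exceeds the Montgomery--Taylor proportion $67.25\%$. To reach it we combine the pair correlation of the zeros with Conrey's mollified second moment, which supplies information at frequencies beyond the range of Montgomery's theorem.
\end{abstract}

\maketitle

\section{Introduction}

The ordinates of the zeros of the Riemann zeta function $\zeta(s)$ are expected to repel each other. Little of this repulsion has been proved. Without the Riemann hypothesis (RH) there is an extra obstacle, since a zero off the critical line shares its ordinate with its mirror image.

List the non-trivial zeros in the upper half-plane, with multiplicity, as $\rho_n=\beta_n+i\gamma_n$, where $0<\gamma_1\leq\gamma_2\leq\cdots$. The number of those with $\gamma_n\leq T$ is
$$N(T)\sim \frac{T}{2\pi}\log T,$$
so the mean spacing at height $T$ is about $2\pi/\log T$. For $c>0$ put
$$B_0(T,c):=\#\left\{n\geq 2:\ \gamma_n\leq T,\ \min(\gamma_{n+1}-\gamma_n,\gamma_n-\gamma_{n-1})>\frac{2\pi c}{\log T}\right\}.$$
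The zeros counted here are called $c$-isolated. They are simple and lie on the critical line. Montgomery's pair correlation conjecture \cite{Mo} predicts that their proportion tends to $1$ as $c\to0$, and the GUE hypothesis predicts that it is positive for every $c>0$.

Assuming RH, Montgomery and Taylor showed that the proportion of simple zeros is at least
\begin{equation}\label{Eq:MT}
\frac32-\frac1{\sqrt2}\cot\left(\frac1{\sqrt2}\right)=0.67250\ldots.
\end{equation}
An argument found by Claude and verified by Alp\"oge and Furman \cite{AlFu} gives the same proportion of simple zeros on the critical line unconditionally, and Lamzouri \cite{La1} gave a Hilbert space proof. The constant was then raised slightly by Wang \cite{Wa}, and to $0.67353$ by Knausg{\aa}rd \cite{Kn}, whose paper surveys the intermediate work.

\subsection{Isolated zeros}
Gonek and Sahay \cite{GoSa} asked whether there are infinitely many $c$-isolated zeros for some $c>0$. This was settled in two independent works. Ang\'on, Ross, Tang and Zhao \cite{ARTZ} obtained the proportion $0.345$ with $c=1/4$. Lamzouri \cite[Theorem 1.1]{La2} obtained $0.50875$ with $c=1/6$, and $0.6552$ with an unspecified small $c$. Our first result takes the last proportion beyond \eqref{Eq:MT}, with an explicit value of $c$.

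\begin{thm}\label{Thm:Small}
We have
$$\liminf_{T\to\infty}\frac{B_0(T,1/200)}{N(T)}\geq 0.677.$$
\end{thm}

This proportion is also larger than the one obtained in \cite{Kn} for the weaker property of being simple and on the critical line. Our second result concerns the distance to the neighbouring ordinates, which we increase from $1/4$ to $3/5$ of the mean spacing.

\begin{thm}\label{Thm:Large}
We have $\liminf_{T\to\infty}B_0(T,c)/N(T)\geq \delta(c)$ for the following values:
$$\begin{array}{c|ccccc}
c&1/6&1/4&3/10&1/2&3/5\\ \hline
\delta(c)&0.62&0.55&0.50&0.30&0.05
\end{array}$$
\end{thm}

\begin{rem}
Both theorems are unconditional, and both fall short of the conjectures above. We do not obtain a proportion tending to $1$ as $c\to0$, nor a positive proportion for any $c\geq1$. The first of these would imply that almost all zeros are simple. Even on RH, the known proportions of simple zeros are only $19/27$ (see \cite{CGG}, \cite{BuHB}) and, very recently, $0.7127$ (see Xu \cite{Xu}).
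\end{rem}

\subsection{The method}
We work in the Hilbert space setting of \cite{La1}. Close zeros are grouped into pairs and triples, as in \cite{ARTZ} and \cite{La2}, and our estimates for these groups are those of \cite{ARTZ}. From \cite{La2} we take the observation that a critical zero near the ordinate of a non-critical zero makes an extra contribution, unless the latter is far from the line. Proposition \ref{Pro:Hilbert} combines all these contributions without loss, and leads to Theorem \ref{Thm:Large}.

To pass \eqref{Eq:MT} we need a further arithmetic input. The configurations that are nearly extremal for the pair correlation method resemble subsets of a lattice. An exponential sum over such a set concentrates near the integer frequencies. On the other hand, if $M$ is a mollifier then $1-\zeta M$ equals $1$ at every zero. Conrey's theorem \cite{Co} implies that the spectrum of this function is spread over the frequencies in $[0,11/7]$ with bounded density. Proposition \ref{Pro:Sieve} turns the conflict between these facts into an inequality. We apply it only to a well-spaced set of critical zeros, so that non-critical zeros are never tested at frequencies above $1$.

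Several ingredients of this step have precedents. Radziwi{\l}{\l} \cite{Ra} used the values of $1-\zeta M$ at the zeros in the opposite direction, to bound its mean square from below. Information at frequencies above $1$ was obtained on the generalized Riemann hypothesis in \cite{GGOS}, and test functions that are negative there were used conditionally in \cite{CGL}. Xu \cite{Xu} combines Montgomery's method with mollified moments on RH. Finally, the device of pairing off close zeros and applying the large sieve to the rest appears in \cite{Kn}, where it is also credited to Freund.

\section{Hilbert space inequalities for a multiset of complex numbers}

We write $\widehat f(\xi)=\int f(u)e^{-2\pi i\xi u}\,du$ and $\sinc x=\sin(\pi x)/(\pi x)$. Let $\eta,\widetilde\eta\in C_c^\infty((-1/2,1/2))$ be real and even, with
\begin{equation}\label{Eq:Majorant}
\int\eta(u)^2\,du=1\qquad\text{and}\qquad \widetilde\eta(u)^2\leq\frac32\sinc^2\left(\frac{3u}4\right).
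\end{equation}
Put
$$f=\eta^2,\qquad g=\eta\widetilde\eta,\qquad K=\widehat f,\qquad K_1=\widehat g,\qquad p(y)=\frac{2K(iy)^2}{1+K(2iy)}.$$
Then $K(0)=1$, and $K$ decreases on $[0,1]$ because $f\geq0$.

In this section $\mc Z$ is a multiset of $N$ complex numbers, invariant under conjugation, and all sums and cardinalities respect multiplicity. Let $q$ be the number of elements with $\im z>0$, and $q_Y$ the number with $\im z>Y$. An element is $c$-isolated if its real part is more than $c$ away from the real part of each of the other $N-1$ elements. A set of real numbers is \emph{well-spaced} if its points are at least $3/4$ apart.

\subsection{The main inequality}
For a well-spaced set $\mc S\subset\mc Z\cap\R$, put $\mc B=\mc Z\setminus\mc S$ and
$$\mc E(\mc S):=\sum_{z,z'\in\mc B}K(z-z')^2+2\sum_{x\in\mc S}\sum_{z\in\mc B}K_1(x-z)^2.$$

\begin{pro}\label{Pro:Hilbert}
Partition the real elements of $\mc B$ into blocks $\mc G$ of one, two or three elements. When $|\mc G|\geq2$, let $k_{\mc G}\geq0$ be a lower bound for $K(x-x')$ over consecutive elements $x,x'$ of $\mc G$. Then
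$$\mc E(\mc S)\geq 4q+\sum_{|\mc G|\geq2}(1+k_{\mc G}^2)|\mc G|+\sum_{\mc G=\{x\}}(1+p_x)^2$$
for certain numbers $p_x\geq0$. These satisfy
\begin{equation}\label{Eq:px}
p_x\geq\cos^2(\pi c)\,p(\im z)
\end{equation}
whenever $z\in\mc Z$ is non-real and $|x-\re z|\leq c\leq1/2$.
\end{pro}

\begin{proof}
In $L^2((-1/2,1/2))$ let $v_z(u)=\eta(u)e^{-2\pi iuz}$, so that $\langle v_z,v_{\overline{z'}}\rangle=K(z-z')$. Put $w_x=v_x$ for real $x\in\mc B$, and $w_x(u)=\widetilde\eta(u)e^{-2\pi iux}$ for $x\in\mc S$. Write $v\otimes w$ for the operator $\phi\mapsto\langle\phi,w\rangle v$, and define the self-adjoint operators
$$R=\sum_{x\in\mc Z\cap\R}w_x\otimes w_x,\qquad Q=\sum_{z\in\mc Z\setminus\R}v_z\otimes v_{\overline z},\qquad W=R+Q.$$
Let $\Gamma$ be the Gram matrix of the vectors $w_x$, and $\Gamma_{\mc S}$ its block indexed by $\mc S$. Expanding the square gives
\begin{equation}\label{Eq:TraceW}
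\tr W^2=\mc E(\mc S)+\tr\Gamma_{\mc S}^2.
\end{equation}

With $v_z^\pm=(v_z\pm v_{\overline z})/2$ we have
$$Q=2\sum_{\im z>0}\big(v_z^+\otimes v_z^+-v_z^-\otimes v_z^-\big),\qquad \tr Q=2q.$$
Let $\Pi$ be the orthogonal projection onto the span of these $v_z^+$, and let $\Pi'=I-\Pi$. Then $\Pi$ has rank at most $q$. The operator $H=-\Pi'Q\Pi'$ is positive semidefinite, and $\tr(\Pi Q)=2q+\tr H$. Let $\Gamma'$ be the Gram matrix of the vectors $\Pi w_x$. Applying $t^2\geq4t-4$ to the eigenvalues of $\Pi W\Pi$ on the range of $\Pi$, we get
\begin{equation}\label{Eq:Top}
\tr(\Pi W\Pi)^2\geq4\tr(\Pi W)-4q=4q+4\tr\Gamma'+4\tr H.
\end{equation}

For $t\geq0$ let $\Psi(t)=\max_{0\leq a\leq2}(2at-a^2)$. If $B$ is positive semidefinite and $0\leq A\leq2I$, then computing in an eigenbasis of $B$ shows that
\begin{equation}\label{Eq:Variational}
\tr\Psi(B)\geq2\tr(AB)-\tr A^2,
\end{equation}
with equality for $A=\min(B,2)$. Taking $B=\Pi'R\Pi'$ and this $A$, we find
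$$\tr(\Pi'W\Pi')^2\geq2\tr\big(A(B-H)\big)-\tr A^2\geq\tr\Psi(B)-4\tr H.$$
The non-zero eigenvalues of $B$ are those of $\Gamma-\Gamma'$, the Gram matrix of the vectors $\Pi'w_x$. We add \eqref{Eq:Top} and apply \eqref{Eq:Variational} to $\Gamma-\Gamma'$. This gives, for every matrix $0\leq A\leq2I$,
\begin{equation}\label{Eq:Master}
\tr W^2\geq4q+2\tr(A\Gamma)-\tr A^2+2\tr\big((2I-A)\Gamma'\big).
\end{equation}

We take $A$ block diagonal, with one block for $\mc S$ and one for each $\mc G$. Every block contributes a non-negative amount to the last term of \eqref{Eq:Master}, and we keep this amount only for the singletons.

The Fourier transform of $\frac32\sinc^2(3u/4)$ is $2\max(1-4|x|/3,0)$. Since $\mc S$ is well-spaced, \eqref{Eq:Majorant} gives $\|\sum_{\mc S}a_xw_x\|^2\leq2\sum_{\mc S}|a_x|^2$, that is, $\Gamma_{\mc S}\leq2I$. We may thus use the block $\Gamma_{\mc S}$, which contributes $\tr\Gamma_{\mc S}^2$.

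For a pair or a triple we put $k=k_{\mc G}\leq1$ and use
$$\begin{pmatrix}1&k\\k&1\end{pmatrix}\qquad\text{or}\qquad\begin{pmatrix}1&k/2&0\\k/2&1&k/2\\0&k/2&1\end{pmatrix}.$$
These matrices have their eigenvalues in $[0,2]$, and contribute at least $2+2k^2$ and $3+3k^2$ respectively.

For a singleton $\{x\}$ we put $p_x=\|\Pi v_x\|^2\in[0,1]$ and use the entry $1-p_x$. Its contribution is
$$2(1-p_x)-(1-p_x)^2+2(1+p_x)p_x=(1+p_x)^2.$$
Comparing with \eqref{Eq:TraceW} proves the inequality.

Finally, let $z$ be as in \eqref{Eq:px} and $y=\im z$. Then $\|v_z^+\|^2=(1+K(2iy))/2$ and
$$\langle v_x,v_z^+\rangle=\int f(u)\cosh(2\pi yu)\cos\big(2\pi(x-\re z)u\big)\,du\geq\cos(\pi c)K(iy).$$
As $v_z^+$ lies in the range of $\Pi$, the bound \eqref{Eq:px} follows.
\end{proof}

\subsection{Counting the isolated elements}
Our first application takes $\mc S$ empty.

\begin{pro}\label{Pro:Large}
Let $0<c<1$ with $K(c)\geq0$, and let $N_c$ be the number of $c$-isolated elements of $\mc Z$. Let $Y>0$ and $0\leq p_0\leq\sqrt2-1$. If $p_0>0$, assume that $c\leq1/2$ and that $\cos^2(\pi c)p(y)\geq p_0$ for $0\leq y\leq Y$. Then
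$$\min\left(K(c)^2,\frac{(1+p_0)^2}2\right)(N-N_c)\leq\sum_{z,z'\in\mc Z}K(z-z')^2-N+2(2p_0+p_0^2)q_Y.$$
\end{pro}

\begin{proof}
Let $\mc C$ consist of the real elements within $c$ of another real element; it includes all multiple real elements. It splits into chains of at least two elements with consecutive gaps at most $c$, and hence into pairs and triples with $k_{\mc G}=K(c)$. We treat all other real elements as singletons.

Let $\mc A$ be the set of singletons that are not $c$-isolated, so that $N-N_c=|\mc C|+|\mc A|+2q$. Each $x\in\mc A$ is within $c$ of $\re z$ for some $z$ with $\im z>0$. The points of $\mc A$ are more than $c$ apart, so each $z$ serves at most two of them. In particular $|\mc A|\leq2q$. With $e=2p_0+p_0^2\leq1$, Proposition \ref{Pro:Hilbert} gives
$$\mc E(\emptyset)-N\geq K(c)^2|\mc C|+2q+e(|\mc A|-2q_Y).$$
Since $|\mc A|\leq 2q$, we have $2q+e|\mc A|\geq\frac{1+e}2(2q+|\mc A|)$, and the result follows.
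\end{proof}

\begin{pro}\label{Pro:Small}
Put $\delta_0=0.00033$, and assume that
\begin{equation}\label{Eq:KernelConditions}
K(1/100)^2\geq1-\delta_0,\quad K(3/4)\geq0.3,\quad p(y)\geq0.425\ \text{ for }0\leq y\leq1.3.
\end{equation}
Let $E\subset\R$ contain all but $N'$ of the real elements of $\mc Z$, and let $0\leq\tau\leq0.09$. Then there are a set $\mc I$ of $1/200$-isolated elements and a well-spaced set $\mc S\subset\mc I\cap E$ such that
$$\mc E(\mc S)+(1+\tau)|\mc S|\geq(2-\delta_0)(N-|\mc I|)+(1+\tau)|\mc I|-q_{1.3}-N'.$$
\end{pro}

\begin{proof}
Let $\mc C$ consist of the real elements within $1/100$ of another real element. Let $\mc A$ be the set of the other real elements that lie within $1/200$ of the real part of a non-real element. Let $\mc I$ be the set of the remaining real elements. Choose a maximal family of disjoint pairs in $\mc I\cap E$ whose two points are less than $3/4$ apart, and let $\mc S$ be the set of unpaired points of $\mc I\cap E$. It is well-spaced.

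We apply Proposition \ref{Pro:Hilbert}, in which each non-real element contributes $2$. Splitting $\mc C$ into pairs and triples, we get at least $2-\delta_0$ for each of its elements.

The points of $\mc A$ are taken as singletons. They are more than $1/100$ apart, so each $z$ with $\im z>0$ serves at most one of them. By \eqref{Eq:px}, all but at most $q_{1.3}$ of them satisfy $p_x\geq0.425\cos^2(\pi/200)>\sqrt2-1$ and contribute at least $2$. The others contribute at least $1$.

Each paired point of $\mc I\cap E$ contributes at least $1.09\geq1+\tau$. Each of the at most $N'$ points of $\mc I\setminus E$ contributes at least $1$ as a singleton. Adding these contributions completes the proof.
\end{proof}

\section{Mean values and a sieve inequality for critical zeros}

Put $L=\log T$ and $X=TL/(2\pi)\sim N(T)$. We shall use the multiset
$$\mc Z_T:=\left\{-i\left(\rho_n-\frac12\right)\frac L{2\pi}:\ 0<\gamma_n\leq T\right\},$$
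which is invariant under conjugation by the functional equation. Its real parts are the numbers $\gamma_nL/(2\pi)$, so it has $B_0(T,c)+O(1)$ elements that are $c$-isolated. All auxiliary functions below are fixed as $T\to\infty$.

\subsection{The arithmetic inputs}

\begin{lem}\label{Lem:PairCorrelation}
We have
$$\sum_{z,z'\in\mc Z_T}K(z-z')^2=\big(C(f)+o(1)\big)N(T),$$
where
$$C(f):=(f*f)(0)+2\int_0^1\alpha\,(f*f)(\alpha)\,d\alpha.$$
\end{lem}

\begin{proof}
We follow \cite[Lemma 3.2]{La1}. Let $r$ be smooth, real, even and supported in $[-1,1]$. The unconditional pair correlation formula \cite[Lemma 5]{BGST} states that
$$\sum_{z,z'\in\mc Z_T}\frac{\widehat r(z-z')}{1+\pi^2(z-z')^2/L^2}=\left(r(0)+2\int_0^1\alpha r(\alpha)\,d\alpha+o(1)\right)X.$$
Apply this to $r=f*f$ and to $r''$, and use $\widehat r(z)-\widehat{r''}(z)/(4L^2)=(1+\pi^2z^2/L^2)K(z)^2$.
\end{proof}

Fix $0<\theta<4/7$. For a polynomial $P$ with $P(0)=0$ put
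$$M_T(s,P):=\sum_{n\leq T^\theta}\frac{\mu(n)}{n^s}P\left(1-\frac{\log n}{\theta\log T}\right).$$
The next lemma is the Proposition of Conrey \cite{Co}, integrated over the centre of its Gaussian weight; see also \cite[Section 5]{CoSn}.

\begin{lem}[Conrey]\label{Lem:Conrey}
Let $P_1,P_2$ be polynomials vanishing at $0$, and let $\phi$ be continuous on $[1,2]$. With $s=1/2+it$, the quantity
$$\frac1T\int_T^{2T}\phi\Big(\frac tT\Big)\zeta\Big(s+\frac aL\Big)\zeta\Big(1-s+\frac{a'}L\Big)M_T(s,P_1)M_T(1-s,P_2)\,dt$$
tends, uniformly for bounded $a,a'\in\C$, to $\int_1^2\phi$ multiplied by
$$P_1(1)P_2(1)+\frac1\theta\int_0^1e^{-(a+a')u}\,du\int_0^1(P_1'-a\theta P_1)(v)\,(P_2'-a'\theta P_2)(v)\,dv.$$
\end{lem}

We first deduce that very few zeros are far from the critical line.

\begin{lem}\label{Lem:Density}
For large $T$, the multiset $\mc Z_T$ satisfies $q_{1.3}\leq0.00014\,N(T)$.
\end{lem}

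\begin{proof}
Let $Y=1.16$, $a=2\pi Y$ and $\sigma=1/2+a/L$. Let $P$ be a real polynomial with $P(0)=0$ and $P(1)=1$, and put $F(s)=\zeta(s)M_T(s-a/L,P)$. Littlewood's lemma (see \cite[Chapter IX]{Ti}) and the concavity of the logarithm give
$$2\pi\sum_{\substack{T<\gamma_n\leq2T\\ \beta_n>\sigma}}(\beta_n-\sigma)\leq\frac T2\log\left(\frac1T\int_T^{2T}|F(\sigma+it)|^2\,dt\right)+O(L^2).$$
We evaluate the mean square by Lemma \ref{Lem:Conrey}, with $P$ close to $\sinh(a\theta v)/\sinh(a\theta)$ in $C^1[0,1]$. Its limit can be made arbitrarily close to
$$1+\frac{1-e^{-2a}}{e^{2a\theta}-1},$$
which is less than $1.000242$ when $\theta$ is close to $4/7$. Hence, for large $T$, the proportion of the zeros in $(T,2T]$ with $(\beta_n-1/2)L/(2\pi)>1.299$ is at most
$$\frac{0.000242}{4\pi(1.299-1.16)}<0.000139.$$
We apply this to the intervals $(2^{-j}T,2^{1-j}T]$ with $1\leq j\leq30$, and bound the number of lower zeros trivially.
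\end{proof}

\subsection{The spectrum of the mollified zeta function}
Let $m$ be a real polynomial on $[0,\theta]$, extended by zero to $(\theta,\infty)$. Put
$$\lambda=\int_0^\theta m(u)\,du,\qquad P(v)=\int_{\theta(1-v)}^\theta m(u)\,du,\qquad\kappa=f*f-g*g,$$
and, for $\alpha\geq0$,
\begin{equation}\label{Eq:V}
V(\alpha):=\int_{\max(0,\alpha-1)}^\alpha\big(m(u)-\kappa(\alpha)\big)^2\,du.
\end{equation}
The function $\kappa$ is smooth with compact support in $(-1,1)$, and $V$ vanishes beyond $1+\theta$.

Let $0\leq\chi\leq1$ be smooth, with compact support in $(0,1)$ avoiding the points $2^{-j}$. For $x/X$ in this support, write $s=1/2+it$ with $t=2\pi x/L$. Let $T'=2^{-j}T$ be determined by $T'<t<2T'$, and define
$$D(s)=\frac1L\sum_n\frac{\Lambda(n)}{n^s}\kappa\left(\frac{\log n}L\right),\qquad G(x)=\lambda-\zeta(s)M_{T'}(s,P)+D(s).$$
For a function $F$ of $x$ we write $F^\sharp(\alpha)=\int\chi(x/X)F(x)e^{2\pi i\alpha x}\,dx$.

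\begin{lem}\label{Lem:Spectrum}
For every continuous function $\varphi$ of at most polynomial growth,
$$\lim_{T\to\infty}\frac1X\int_\R\varphi(\alpha)|G^\sharp(\alpha)|^2\,d\alpha=\int\chi^2\cdot\int_0^\infty\varphi(\alpha)V(\alpha)\,d\alpha.$$
\end{lem}

\begin{proof}
Let $\partial=-\frac1{2\pi i}\frac d{dx}=-\frac1L\frac d{ds}$. Write $[F_1,F_2]$ for the limiting mean of $F_1\overline{F_2}$ with respect to the weight $\chi(x/X)^2$. We claim that
\begin{equation}\label{Eq:Moments}
[\partial^jG,\partial^kG]=\int_0^\infty\alpha^{j+k}V(\alpha)\,d\alpha\qquad(j,k\geq0).
\end{equation}
It suffices to treat each of the finitely many dyadic ranges separately. In each of them $\log T'\sim L$. Put $G_0=\lambda-\zeta M_{T'}$.

We first consider the products that involve $D$ or a constant. In these we use $\zeta(s)=\sum_{n\leq T}n^{-s}+O(T^{-1/2})$ (see \cite[Theorem 4.11]{Ti}). This holds for $|\re s-1/2|\leq1/L$, so we may apply powers of $\partial$ to it. The error is negligible, since all the Dirichlet polynomials multiplying it have mean square $L^{O(1)}$. The length of $D$ is at most $T^{1-\eps'}$ for some $\eps'>0$. Therefore repeated integration by parts removes all off-diagonal terms.

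It follows that $[\partial^j(\zeta M_{T'}),1]$ equals $\lambda$ if $j=0$, and $0$ otherwise. The coefficient of $G_0$ at a prime $\ell$ is $-\int_0^{\log \ell/\log T'}m$, and higher prime powers contribute $O(1/L)$. The prime number theorem thus gives
\begin{align}
[\partial^jG_0,\partial^kD]&=-\int_0^1\alpha^{j+k}\kappa(\alpha)\int_0^\alpha m(u)\,du\,d\alpha,\label{Eq:Cross}\\
[\partial^jD,\partial^kD]&=\int_0^1\alpha^{j+k+1}\kappa(\alpha)^2\,d\alpha.\label{Eq:Primes}
\end{align}

Next, shifting $s$ by $a/\log T'$ in $M_{T'}(s,P)$ replaces $P$ by $P_a(v)=P(v)e^{-a\theta(1-v)}$. We have
$$P_a(1)=\lambda,\qquad (P_a'-a\theta P_a)(v)=\theta\, m\big(\theta(1-v)\big)e^{-a\theta(1-v)}.$$
With $P_1=P_a$ and $P_2=P_{a'}$, the main term of Lemma \ref{Lem:Conrey} is therefore
$$\lambda^2+\int_0^1\int_0^\theta m(w)^2e^{-(a+a')(u+w)}\,dw\,du.$$
To compute a given derivative at $a=a'=0$, we may replace the exponentials in $P_a$ and $P_{a'}$ by Taylor polynomials. Lemma \ref{Lem:Conrey} then applies, and Cauchy's formula allows us to differentiate its limit. After subtracting the constant $\lambda$ we obtain
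$$[\partial^jG_0,\partial^kG_0]=\int_0^1\int_0^\theta m(w)^2(u+w)^{j+k}\,dw\,du.$$
Together with \eqref{Eq:Cross} and \eqref{Eq:Primes}, this proves \eqref{Eq:Moments}.

Each derivative falling on $\chi(x/X)$ gains a factor $1/X$. Hence Plancherel's theorem and \eqref{Eq:Moments} prove the lemma for polynomials $\varphi$. The limiting measure has compact support, so the method of moments gives weak convergence. Since all moments are bounded, the convergence extends to every $\varphi$ in the statement.
\end{proof}

\subsection{The sieve inequality}

\begin{pro}\label{Pro:Sieve}
Let $\omega\geq0$ be even, continuous and compactly supported, and positive on $[-11/7,11/7]$. Let $d\in\R$ and $\eps>0$, and put
$$J:=2\int_0^{11/7}\frac{V(\alpha)}{\omega(\alpha)}\,d\alpha.$$
For large $T$ there is a set $E\subset\R$, containing all but at most $\eps N(T)$ of the real elements of $\mc Z_T$, such that every well-spaced set $\mc S\subset\mc Z_T\cap E$ satisfies
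\begin{multline*}
2\sum_{x\in\mc S}\Big(d+2\lambda+\kappa(0)-\sum_{z\in\mc Z_T}\widehat\kappa(x-z)\Big)\\
\leq\sum_{x,x'\in\mc S}\widehat\omega(x-x')+\left(\frac{d^2}{\omega(0)}+J+\eps\right)N(T).
\end{multline*}
\end{pro}

\begin{proof}
Choose $\chi$ as above, equal to $1$ on a finite union of intervals of total length greater than $1-\eps/2$. Let $E=\{x:\chi(x/X)=1\}$. The first assertion follows from the asymptotic formula for $N(T)$.

The explicit formula and Stirling's formula give, uniformly for $x\in E$,
$$\sum_{z\in\mc Z_T}\widehat\kappa(x-z)=\kappa(0)-2\re D(s)+o(1).$$
Here the polar terms and the zeros with ordinates outside $(0,T]$ are negligible. Indeed, $x$ is at distance $\gg X$ from both $0$ and $X$, and $\widehat\kappa(z)\ll_A T^{1/2}|z|^{-A}$ for $|\im z|\leq L/(4\pi)$.

Put $F=d+G+\overline G$. Since $\zeta(s)=0$ for $x\in\mc S$, and $|\mc S|\ll X$, the left hand side of the desired inequality equals $2\sum_{x\in\mc S}F(x)+o(X)$.

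Let $S(\alpha)=\sum_{x\in\mc S}e^{-2\pi i\alpha x}$ and $\omega_1(\alpha)=\omega(\alpha)+\eps_1/(1+\alpha^2)$, where $\eps_1>0$. Fourier inversion gives
$$2\sum_{x\in\mc S}F(x)=2\int F^\sharp(\alpha)S(\alpha)\,d\alpha\leq\int\omega_1|S|^2+\int\frac{|F^\sharp|^2}{\omega_1}.$$
As $\mc S$ is well-spaced, the first integral on the right is
$$\sum_{x,x'\in\mc S}\Big(\widehat\omega(x-x')+\pi\eps_1e^{-2\pi|x-x'|}\Big)=\sum_{x,x'\in\mc S}\widehat\omega(x-x')+O(\eps_1X).$$

For the second integral we use Lemma \ref{Lem:Spectrum}. Up to the factor $\int\chi^2\leq1$, the limiting measures attached to $d$, $G$ and $\overline G$ are a mass $d^2$ at the origin, $V(\alpha)\,d\alpha$ on $(0,\infty)$, and its reflection. They are mutually singular, so a continuous partition of unity and the Cauchy--Schwarz inequality show that the cross terms are $o(X)$. Therefore
$$\int\frac{|F^\sharp|^2}{\omega_1}\leq\left(\frac{d^2}{\omega(0)}+J+o(1)\right)X.$$
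Taking $\eps_1$ small completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{Thm:Small} and \ref{Thm:Large}}

We first reduce Theorem \ref{Thm:Small} to a choice of test functions.

\begin{pro}\label{Pro:Criterion}
Assume \eqref{Eq:KernelConditions}. Let $b$ be real, even, continuous and compactly supported, with $\widehat b\geq0$ on $\R$. Suppose that
$$\omega:=2\,g*g-f*f-b$$
is non-negative, and positive on $[-11/7,11/7]$. Let $d\in\R$ and $0\leq\tau\leq0.09$ satisfy
$$1+\tau\leq\widehat b(0)+2d+4\lambda+2\kappa(0).$$
Then
$$\liminf_{T\to\infty}\frac{B_0(T,1/200)}{N(T)}\geq\frac{2-\delta_0-C(f)-d^2/\omega(0)-J-0.00014}{1-\delta_0-\tau}.$$
\end{pro}

\begin{proof}
Take $E$ from Proposition \ref{Pro:Sieve}, and then $\mc I$ and $\mc S$ from Proposition \ref{Pro:Small}. Since $\widehat\kappa=K^2-K_1^2$ and $2K_1^2-K^2=\widehat\omega+\widehat b$, we have
\begin{align*}
\sum_{z,z'\in\mc Z_T}K(z-z')^2-2\sum_{x\in\mc S}\sum_{z\in\mc Z_T}\widehat\kappa(x-z)
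&=\mc E(\mc S)+\sum_{x,x'\in\mc S}(\widehat\omega+\widehat b)(x-x')\\
&\geq\mc E(\mc S)+\widehat b(0)|\mc S|+\sum_{x,x'\in\mc S}\widehat\omega(x-x').
\end{align*}
When we combine this with Proposition \ref{Pro:Sieve}, the sums of $\widehat\kappa$ and of $\widehat\omega$ cancel. By Lemma \ref{Lem:PairCorrelation} we are left with
$$\mc E(\mc S)+(1+\tau)|\mc S|\leq\left(C(f)+\frac{d^2}{\omega(0)}+J+2\eps\right)N(T).$$
We now apply Proposition \ref{Pro:Small} and Lemma \ref{Lem:Density}, solve for $|\mc I|$, and let $\eps\to0$.
\end{proof}

\subsection{The test functions}
We give step functions first and smooth them afterwards. Divide $[-1/2,1/2]$ into $21$ equal intervals, numbered $0,\dots,20$. Let $f$ and $g$ take the values $f_i=f_{20-i}$ and $g_i=g_{20-i}$ on the $i$-th interval. Let $m=m_i$ on $[i/21,(i+1)/21)$, with $m_i=0$ for $i\geq12$. The values are
\begin{align*}
10^3(f_i)_{i=0}^{10}&=(886,943,958,973,1004,1020,1032,1046,1052,1057,1058),\\
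10^3(g_i)_{i=0}^{10}&=(899,864,908,946,986,1007,1023,1035,1040,1042,1043),\\
10^4(m_i)_{i=0}^{11}&=(294,288,282,275,266,256,244,232,219,205,189,167).
\end{align*}
Thus $\int f=1$ and $\lambda=0.2917/21$. We take $d=0.0304$ and define $b$ by
$$\widehat b(x)=0.865\,\sinc^2(x)\left(\frac{\sin(5\pi x/21)}{5\sin(\pi x/21)}\right)^2\left(1+0.26\cos\frac{10\pi x}{21}-0.26\cos\frac{24\pi x}{21}\right).$$
Clearly $\widehat b\geq0$ and $\widehat b(0)=0.865$.

\begin{lem}\label{Lem:Conditions}
The step functions $\eta=\sqrt f$ and $\widetilde\eta=g/\sqrt f$ on $[-1/2,1/2]$ satisfy \eqref{Eq:Majorant}. Moreover, $K(x)\geq\sinc x$ for $0\leq x\leq1$, and the inequalities \eqref{Eq:KernelConditions} hold strictly.
\end{lem}

\begin{proof}
We have $g_i^2/f_i<0.92$ for $0\leq i\leq3$, and $g_i^2/f_i<1.03$ for all $i$. The majorant in \eqref{Eq:Majorant} exceeds $0.92$ for $|u|\leq1/2$, and exceeds $1.2$ for $|u|\leq1/3$. This proves \eqref{Eq:Majorant}.

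For $0\leq x\leq1$, both $f(u)$ and $\cos(2\pi xu)$ are non-increasing on $[0,1/2]$. Chebyshev's integral inequality gives $K(x)\geq\sinc x$, and the first two conditions in \eqref{Eq:KernelConditions} follow.

For the third, note that $p(0)=1$. For $y>0$ put $w=\pi y\leq4.09$ and $h(u)=\cosh(2wu)/\cosh w$, so that $0\leq h\leq1$ on $[-1/2,1/2]$. For $0\leq t\leq2$ we have
$$p(y)=\frac{(\int fh)^2}{\int fh^2}\geq\int f\,(2th-t^2h^2)\geq0.886\int_{-1/2}^{1/2}(2th-t^2h^2).$$
With $t=1$, the last integral is at least $(\tanh w)/w$, which exceeds $0.48$ for $w\leq2$. With $t=2$ it equals
$$\frac2w\left(\tanh w-\frac w{\cosh^2w}\right).$$
The bracket increases with $w$. It exceeds $0.822$ at $w=2$, and $0.982$ at $w=3.4$. So the integral also exceeds $0.48$ on $[2,3.4]$ and on $[3.4,4.09]$. Hence $p(y)\geq0.886\cdot0.48>0.425$.
\end{proof}

\begin{lem}\label{Lem:Numerics}
For these functions, $\omega$ is non-negative, and positive on $[-11/7,11/7]$. Furthermore,
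$$C(f)<1.3282,\qquad\frac{d^2}{\omega(0)}<0.0206,\qquad J<0.018,$$
and $\widehat b(0)+2d+4\lambda+2\kappa(0)>1.06527$.
\end{lem}

\begin{proof}
The functions $f*f$, $g*g$ and $b$ are linear between consecutive multiples of $1/21$. For $j\geq0$ we have $(f*f)(j/21)=R_j/21$, where $R_j=\sum_if_if_{i+j}$, and similarly for $g$. We find $R_0=21.059858$ and $\sum_jjR_j=1502.99661$. Hence
$$C(f)=\frac{R_0}{21}+\frac1{21^3}\left(\frac{R_0}3+2\sum_jjR_j\right)=1.328194\ldots.$$

The function $b$ is $0.865$ times the convolution of $\max(1-|\alpha|,0)$ with the discrete measure whose Fourier transform is the product of the last two factors of $\widehat b$. Carrying out this convolution gives, for $j\geq0$,
$$b(j/21)=\frac{0.865}{21}\Big(\max(21-j,0)+2U_j-U_{|21-j|}\Big),$$
where $U_j=0$ for $j\geq16$ and
\begin{align*}
10^4(U_j)_{j=0}^{15}=(&1100,5100,7448,8492,8580,8060,7280,6292,\\
&5148,3952,2808,1820,1040,520,208,52).
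\end{align*}
Table \ref{Tab:Values} lists $\kappa_j=\kappa(j/21)$, rounded to the nearest digit, and the value $\omega_j$ of $\omega(j/21)$, rounded down. Since $\omega=-b\geq0$ beyond $1$, the assertions on the sign of $\omega$ follow. The row $j=0$ gives the two inequalities that involve $d$.

\begin{table}[ht]
\small
$$\begin{array}{r|rrrr||r|rrrr}
j&10^3\kappa_j&10^3\omega_j&10^6V_j&10^3J_j&j&10^3\kappa_j&10^3\omega_j&10^6V_j&10^3J_j\\ \hline
0&41.959&44.87&0&0.26&17&12.429&13.86&126.4&9.84\\
1&43.147&13.09&10.8&1.01&18&9.893&14.80&155.7&11.90\\
2&36.584&5.38&7.1&1.31&19&5.596&16.67&219.5&16.50\\
3&32.516&1.94&2.5&1.01&20&-1.105&19.40&378.5&35.10\\
4&30.243&1.26&0.8&0.47&21&0&4.53&346.6&30.84\\
5&28.695&1.36&0.4&0.30&22&0&21.00&305.5&11.25\\
6&27.515&1.64&0.5&0.39&23&0&30.67&266.0&7.56\\
7&26.594&2.46&1.1&0.48&24&0&34.97&228.1&5.98\\
8&25.478&4.39&2.2&0.55&25&0&35.34&192.1&5.12\\
9&24.254&7.33&4.2&0.66&26&0&33.19&158.4&4.52\\
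10&22.758&11.08&7.9&0.83&27&0&29.98&127.2&4.04\\
11&21.244&14.44&13.3&1.11&28&0&25.91&98.8&3.65\\
12&19.692&16.99&21.5&1.93&29&0&21.20&73.2&3.30\\
13&18.337&17.77&45.7&3.24&30&0&16.27&50.4&2.89\\
14&17.042&17.15&67.1&4.67&31&0&11.56&30.3&2.26\\
15&15.853&15.72&86.0&6.36&32&0&7.49&13.3&1.06\\
16&14.283&14.48&105.4&8.19&33&0&4.28&0&
\end{array}$$
\caption{The values used to bound $J$.}\label{Tab:Values}
\end{table}

It remains to bound $J$. For $j\geq21$, the function $V$ is linear on $[j/21,(j+1)/21]$. For $j\leq20$ and $0\leq t\leq1$, put $\Delta_j=\kappa_{j+1}-\kappa_j$. Then \eqref{Eq:V} reads
$$21\,V\Big(\frac{j+t}{21}\Big)=\sum_{i<j}(m_i-\kappa_j-t\Delta_j)^2+t(m_j-\kappa_j-t\Delta_j)^2.$$
The second derivative of the right hand side is $2\Delta_j(j\Delta_j+2\kappa_j-2m_j)+6t\Delta_j^2$. Hence $V$ exceeds its chord on this interval by at most
$$e_j:=\frac1{84}\max\big(0,\,-\Delta_j(j\Delta_j+2\kappa_j-2m_j)\big).$$
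Put $e_j=0$ for all other $j$. The entry $V_j$ of the table is $V(j/21)+\max(e_{j-1},e_j)$, rounded up.

Thus $V$ lies below the linear interpolant of the $V_j$, and $\omega$ lies above that of the $\omega_j$. The entry $J_j$ is the value, rounded up, of
$$\int_0^1\frac{(1-t)V_j+tV_{j+1}}{(1-t)\omega_j+t\omega_{j+1}}\,dt=\frac{V_{j+1}-V_j}{\omega_{j+1}-\omega_j}+\frac{V_j\omega_{j+1}-V_{j+1}\omega_j}{(\omega_{j+1}-\omega_j)^2}\log\frac{\omega_{j+1}}{\omega_j}.$$
We conclude that
$$J\leq\frac2{21}\sum_{j=0}^{32}J_j=\frac2{21}\cdot0.18858<0.018.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Small}}
Let $0\leq\psi\leq1$ be smooth and even, vanishing near the endpoints of the $21$ intervals and equal to $1$ outside a set of small measure. Replace $\widetilde\eta$ by $\psi\widetilde\eta$, and $\eta$ by $\psi\eta/\|\psi\eta\|_2$. These functions are smooth and satisfy \eqref{Eq:Majorant}. Take $\theta<4/7$ close to $4/7$, and replace $m$ by a polynomial on $[0,\theta]$ that is close to it in $L^2$. We leave $b$ and $d$ unchanged.

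The resulting changes in $f*f$, $g*g$ and $V$ are uniformly small, and the change in $K$ is uniformly small on compact sets. The function $\omega$ changes only on $[-1,1]$, where it is bounded away from $0$. So \eqref{Eq:KernelConditions} and the conclusions of Lemma \ref{Lem:Numerics} remain true if the approximations are close enough. Proposition \ref{Pro:Criterion} with $\tau=0.06527$ now gives
\begin{align*}
\liminf_{T\to\infty}\frac{B_0(T,1/200)}{N(T)}&\geq\frac{2-0.00033-1.3282-0.0206-0.018-0.00014}{1-0.00033-0.06527}\\
&=\frac{0.63273}{0.9344}>0.677.
\end{align*}
This proves the theorem. \qed

\subsection{Proof of Theorem \ref{Thm:Large}}
We apply Proposition \ref{Pro:Large} to $\mc Z_T$ with $Y=1.3$. As above, each $f$ is replaced by a smooth approximation, which preserves the strict inequalities below.

For $c=1/6$, $1/4$ and $3/10$ we use the step function $f$ and $p_0=0.425\cos^2(\pi c)$. By Lemma \ref{Lem:Conditions}, the quantity $k=\min(K(c)^2,(1+p_0)^2/2)$ exceeds $0.869$, $0.735$ and $0.6575$ respectively. Lemmas \ref{Lem:PairCorrelation}, \ref{Lem:Density} and \ref{Lem:Numerics} give
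$$\liminf_{T\to\infty}\frac{B_0(T,c)}{N(T)}\geq1-\frac{0.3282+2\cdot0.00014}{k}.$$
The right hand side exceeds $0.62$, $0.55$ and $0.50$ respectively.

For $c=1/2$ and $3/5$ we take $p_0=0$, which gives
$$\liminf_{T\to\infty}\frac{B_0(T,c)}{N(T)}\geq1-\frac{C(f)-1}{\min(K(c)^2,1/2)}.$$
Here it pays to use a wider kernel. For $0\leq a<6$ let $f(u)=1-a(u^2-1/12)$ on $[-1/2,1/2]$. This function is positive with integral $1$, and direct integration gives
$$C(f)=\frac43-\frac a{90}+\frac{a^2}{189},\qquad K(c)=\Big(1-\frac a6\Big)\sinc c+\frac{a\,(\sinc c-\cos\pi c)}{2\pi^2c^2}.$$
For $c=1/2$ we take $a=3$. Then $C(f)-1<0.3477$ and $K(c)^2>0.4974$, so the proportion exceeds $0.30$. For $c=3/5$ we take $a=9/2$. Then $C(f)-1<0.3905$ and $K(c)^2>0.4112$, so the proportion exceeds $0.05$. \qed

\begin{thebibliography}{99}

\bibitem{AlFu} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.

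\bibitem{ARTZ} C. Ang\'on, E. Ross, Z. S. Tang and B. Zhao, \emph{Unconditional bounds for two, three and four consecutive moderate gaps between zeros of the Riemann zeta function}, arXiv:2610.22927.

\bibitem{BGST} S. A. C. Baluyot, D. A. Goldston, A. I. Suriajaya and C. L. Turnage-Butterbaugh, \emph{An unconditional Montgomery theorem for pair correlation of zeros of the Riemann zeta-function}, Acta Arith. \textbf{214} (2024), 357--376.

\bibitem{BuHB} H. M. Bui and D. R. Heath-Brown, \emph{On simple zeros of the Riemann zeta-function}, Bull. Lond. Math. Soc. \textbf{45} (2013), 953--961.

\bibitem{CGL} A. Chirre, F. Gon\c{c}alves and D. de Laat, \emph{Pair correlation estimates for the zeros of the zeta function via semidefinite programming}, Adv. Math. \textbf{361} (2020), 106926.

\bibitem{Co} J. B. Conrey, \emph{More than two fifths of the zeros of the Riemann zeta function are on the critical line}, J. Reine Angew. Math. \textbf{399} (1989), 1--26.

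\bibitem{CGG} J. B. Conrey, A. Ghosh and S. M. Gonek, \emph{Simple zeros of the Riemann zeta-function}, Proc. London Math. Soc. (3) \textbf{76} (1998), 497--522.

\bibitem{CoSn} J. B. Conrey and N. C. Snaith, \emph{Applications of the $L$-functions ratios conjectures}, Proc. Lond. Math. Soc. (3) \textbf{94} (2007), 594--646.

\bibitem{GGOS} D. A. Goldston, S. M. Gonek, A. E. \"Ozl\"uk and C. Snyder, \emph{On the pair correlation of zeros of the Riemann zeta-function}, Proc. London Math. Soc. (3) \textbf{80} (2000), 31--49.

\bibitem{GoSa} S. M. Gonek and A. Sahay, \emph{Consecutive moderate gaps between zeros of the Riemann zeta function}, preprint, 2024.

\bibitem{Kn} K. M. Knausg{\aa}rd, \emph{More than $83.9\%$ of the zeros of the Riemann zeta function are distinct and more than $67.35\%$ are simple and on the critical line}, arXiv:2610.08965.

\bibitem{La1} Y. Lamzouri, \emph{A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line}, arXiv:2609.02882.

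\bibitem{La2} Y. Lamzouri, \emph{Isolated zeros of the Riemann zeta function and zeros of linear combinations of Dirichlet $L$-functions}, arXiv:2610.26841.

\bibitem{Mo} H. L. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. \textbf{24}, Amer. Math. Soc., 1973, 181--193.

\bibitem{Ra} M. Radziwi{\l}{\l}, \emph{Limitations to mollifying $\zeta(s)$}, arXiv:1207.6583.

\bibitem{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, second edition, revised by D. R. Heath-Brown, Oxford University Press, 1986.

\bibitem{Wa} B. Wang, \emph{Proportions of the non-trivial zeros of the Riemann zeta function}, arXiv:2609.24167.

\bibitem{Xu} Y. Xu, \emph{Simple zeros of the Riemann zeta-function: a local multiplicity test and long mixed moments}, arXiv:2611.34546.

\end{thebibliography}

\end{document}
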